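\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\re}{\mathbb{R}^n}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[The $T(1)$ theorem under the Dini condition]{Atoms with two scales and the $T(1)$ theorem under the Dini condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $T(1)$ theorem of David and Journ\'e is known for kernels whose modulus of continuity satisfies a Dini condition strengthened by the square root of a logarithm. We prove that the plain Dini condition is enough, and that the theorem fails for every modulus which violates it.

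For Besov and Triebel-Lizorkin spaces of smoothness zero with $1<p<\infty$ we find the best power of the logarithm. The proofs use atoms whose smoothness and cancellation are expressed by two dual inequalities, as in a paper by Scharf, but at two different scales.
\end{abstract}

\maketitle

\section*{Introduction}

This paper determines how regular the kernel of a singular integral operator must be for the $T(1)$ theorem to hold. We answer this question in $L_2(\re)$, and we find the critical logarithmic regularity in the Besov and Triebel-Lizorkin spaces of smoothness zero. Background on singular integrals can be found in \cite{Duo01,Ste93}, and on the function spaces in \cite{Tri83}.

Let the kernel $K$ of an operator $T$ satisfy
\begin{align}
\label{point}
\begin{split}
|K(x,y)|&\leq C|x-y|^{-n},\\
|K(x+h,y)-K(x,y)|+|K(x,y+h)-K(x,y)|&\leq C\,\omega\Big(\frac{|h|}{|x-y|}\Big)|x-y|^{-n}
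\end{split}
\end{align}
for $2|h|\leq|x-y|$. According to David and Journ\'e \cite{DJ84}, if $\omega(t)=t^{\delta}$, then $T$ is bounded on $L_2(\re)$ exactly when it is weakly bounded and $T1,T^t1\in BMO$. Rougher kernels are measured by the conditions
\begin{align}
\tag{$D_\gamma$}
\int_0^1\omega(t)\Big(1+\log\frac1t\Big)^{\gamma}\,\frac{dt}{t}<\infty .
\end{align}
Meyer \cite{Mey85} obtained the $T(1)$ theorem for $\gamma=1$. The value $\gamma=\frac12$ is implicit in Figiel \cite{Fig90} and explicit in Deng, Yan and Yang \cite{DYY98}. It was carried over to non-doubling measures by Grau de la Herr\'an and Hyt\"onen \cite{GH18} and to product spaces by Airta, Martikainen and Vuorinen \cite{AMV22}. For Besov and Triebel-Lizorkin spaces under weak kernel conditions see Han and Hofmann \cite{HH93}.

On the other hand, once $T$ is known to be bounded on $L_2(\re)$, the plain Dini condition $(D_0)$ gives the rest of Calder\'on-Zygmund theory, up to the sharp weighted bounds of Lacey \cite{Lac17}. To our knowledge it has been open whether $(D_0)$ also suffices for the $T(1)$ theorem, with $\gamma=\frac12$ the best available value. We prove:

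\textit{The $T(1)$ theorem holds for all kernels with \eqref{point} if and only if $\omega$ satisfies $(D_0)$.}

For the positive part, an integrated form of \eqref{point} is enough. For the function spaces we put
\begin{align}
\label{gamma}
\gamma(p,q):=\max\Big(\frac1p,\frac1q,\frac12\Big)-\min\Big(\frac1p,\frac1q,\frac12\Big)
\end{align}
and obtain:

\textit{Let $1<p<\infty$ and let $T$ be weakly bounded with $T1=T^t1=0$. Then $T$ is bounded on $\dot B^0_{p,q}$, $1\leq q\leq\infty$, if $(D_\gamma)$ holds with $\gamma=\gamma(p,q)$. It is bounded on $\dot F^0_{p,q}$, $1<q<\infty$, if $(D_\gamma)$ holds with $\gamma=|\frac1q-\frac12|$. Neither exponent can be lowered.}

Our atoms resemble those of Scharf \cite{Sch13}, who built on Skrzypczak \cite{Skr98} and on Triebel and Winkelvoss \cite{TrW96}. There the vanishing of moments is replaced by an inequality for $\int\psi a$, where $\psi$ runs through a H\"older space. Cancellation thereby becomes the dual of smoothness, and one argument controls both the higher and the lower frequencies of an atom. We also use two inequalities but impose cancellation at scale $2^{-l}$ and smoothness only at scale $2^{-l-k}$. The inequality form suits our purpose: the functions we meet need not be localized or integrable, and their cancellation comes from a commutator estimate.

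Section 2 shows that a sum over $l$ of operators producing such atoms has norm at most $Ck^{1+\gamma}$. In Section 3 we split $T$ into these operators. The decisive observation is that all contributions of depth between $k$ and $2k$ telescope into a single one of size $\omega(2^{-k})$. So we only have to sum $k^{1+\gamma}\omega(2^{-k})$ over $k=1,2,4,\ldots$, and this sum is finite exactly under $(D_\gamma)$. We prove a local theorem first, in which $T1$ and $T^t1$ need not vanish, and reach the homogeneous spaces by dilation. The counterexamples close the paper.

Some further ingredients are known. The telescoping in the smoothing parameter is the non-standard form of Beylkin, Coifman and Rokhlin \cite{BCR91}, and the subtraction of paraproducts comes from \cite{DJ84}. Frequency blocks of doubling length were used by Hyt\"onen, Roncal and Tapiola \cite{HRT17} for weighted bounds of rough convolution operators. The counterexamples use the imaginary Riesz products of Salem and Zygmund, see \cite{Zyg59}.

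\section{Preliminaries}

We write $\la f,g\ra=\int fg$ without complex conjugation, and $T^t$ is the transpose with respect to this pairing. The Hardy-Littlewood maximal operator is denoted by $M$. The spectrum of $f$ is the support of $\hat f$. The class $\cZ$ consists of all $f\in\cS=\cS(\re)$ whose spectrum is a compact subset of $\re\setminus\{0\}$, and $\cD=C_c^\infty(\re)$. The constants $c,C$ never depend on the scale parameters $j,k,l$.

\subsection{Function spaces of smoothness zero}
Fix a radial $\eta\in\cD$ with $0\leq\eta\leq1$, $\eta(x)=1$ for $|x|\leq1$ and $\eta(x)=0$ for $|x|\geq2$. Let $S_j$ be the Fourier multiplier with symbol $\eta(2^{-j}\xi)$. Thus $S_jf=\phi_j*f$, where $\phi_j=2^{jn}\phi(2^j\cdot)$ and $\phi\in\cS$ is even. We put
\begin{align*}
\Delta_j=S_j-S_{j-1}\quad(j\in\Z),\qquad D_0=S_0,\quad D_j=\Delta_j\quad(j\geq1),\qquad D_j=0\quad(j<0).
\end{align*}
With $\tilde D_j=D_{j-1}+D_j+D_{j+1}$ we have $\tilde D_jD_j=D_j$.

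Throughout, $1<p<\infty$. For $w$ in the Muckenhoupt class $\cA_p$ we abbreviate $\|f\|_{p,w}=\|f|L_p(w)\|$. The dual space is $L_{p'}(w')$ with $w'=w^{1-p'}\in\cA_{p'}$. Constants depend on $w$ only through an upper bound for its $\cA_p$-constant, and $w=1$ is dropped from the notation.

\begin{Definition}
For $1\leq q\leq\infty$ let
\begin{align*}
\|f|B^0_{p,q}(w)\|=\Big(\sum_{j=0}^\infty\|D_jf\|_{p,w}^q\Big)^{\frac1q},\qquad
\|f|F^0_{p,q}\|=\Big\|\Big(\sum_{j=0}^\infty|D_jf|^q\Big)^{\frac1q}\Big\|_p ,
\end{align*}
with the supremum if $q=\infty$. The norms of $\dot B^0_{p,q}(w)$ and $\dot F^0_{p,q}$ are obtained by using $\Delta_j$, $j\in\Z$, instead. The letter $A$ stands for $B$ or $F$.
\end{Definition}

\begin{Remark}
\label{dual}
We call $T$ bounded on $\dot A^0_{p,q}$ if $\|Tf|\dot A^0_{p,q}\|\leq C\|f|\dot A^0_{p,q}\|$ for all $f\in\cZ$. Here $Tf$ only has to be a functional on $\cZ$, since $\Delta_jTf$ is given by $h\mapsto\la Tf,\Delta_jh\ra$. By H\"older's inequality, boundedness implies
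\begin{align}
\label{bilinear}
|\la Tf,g\ra|\leq C\,\|f|\dot A^0_{p,q}\|\cdot\|g|\dot A^0_{p',q'}\|\quad\text{for } f,g\in\cZ .
\end{align}
For the $B$-spaces, also with weights $w$ and $w'$, the converse follows by inserting finite sums $g=\sum_j\Delta_jh_j$ with $h_j\in\cS$. The same applies to the inhomogeneous spaces, with $\cS$ in place of $\cZ$.
\end{Remark}

For a distribution $b$ we define
\begin{align*}
P_j[b]f=\Delta_jb\cdot S_{j-3}f,\qquad \Pi_b=\sum_{j\in\Z}P_j[b].
\end{align*}
The spectrum of $P_j[b]f$ lies in $\{2^{j-2}\leq|\xi|\leq2^{j+2}\}$. Hence, for $f,g\in\cZ$,
\begin{align}
\label{parapair}
\la\Pi_bf,g\ra=\Big\la b,\sum_j\Delta_j(g\,S_{j-3}f)\Big\ra ,
\end{align}
where the sum is finite and belongs to $\cZ$.

We use the following classical facts. For (i) and (iii) see \cite{Duo01,Ste93}; the operator in (iii) is bounded on $L_2$ by Carleson's lemma and has a standard kernel. For (ii) see \cite{Kur80}, and for (iv), the extrapolation theorem of Rubio de Francia, see \cite{CMP11}.

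\begin{Proposition}
\label{facts}
Let $w\in\cA_p$ and let $J$ be a finite set of integers.

(i) $M$ is bounded on $L_p(w)$. Moreover,
\begin{align*}
\|S_jf\|_{p,w}+2^{-j}\|\nabla S_jf\|_{p,w}\leq C\|f\|_{p,w},\qquad \|f-S_jf\|_{p,w}\leq C2^{-j}\|\nabla f\|_{p,w}.
\end{align*}

(ii) $\|\sum_{j\in J}D_jf\|_{p,w}\leq C\|(\sum_{j\in J}|D_jf|^2)^{1/2}\|_{p,w}$.

(iii) $\|\sum_{j\in J}P_j[b]f\|_{p,w}\leq C\|b|BMO\|\cdot\|f\|_{p,w}$. In (ii) and (iii), $C$ does not depend on $J$.

(iv) Let $1<q<\infty$. If a family of pairs of nonnegative functions satisfies $\|G\|_{q,v}\leq C\|H\|_{q,v}$ for all $v\in\cA_q$, with $C$ as in our convention, then $\|G\|_p\leq C'\|H\|_p$ for all these pairs.
\end{Proposition}

\subsection{Singular integral operators}
A modulus of continuity is a nondecreasing, subadditive function $\omega\not\equiv0$ on $[0,\infty)$ with $\omega(0+)=0$. It satisfies
\begin{align}
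\label{subadd}
\omega(\lambda t)\leq(1+\lambda)\,\omega(t)\quad\text{for }\lambda,t>0 .
\end{align}
By monotonicity and Cauchy's condensation test, $(D_\gamma)$ with $\gamma\geq0$ is equivalent to each of
\begin{align}
\label{condense}
\sum_{k=1}^\infty k^\gamma\omega(2^{-k})<\infty,\qquad\sum_{k=1,2,4,8,\ldots}k^{1+\gamma}\omega(2^{-k})<\infty .
\end{align}

\begin{Definition}
Let $T:\cS\to\cS'$ be linear and continuous, and let its Schwartz kernel $\cK$ agree with a locally integrable function $K$ off the diagonal.

(i) $T$ has an $\omega$-kernel if \eqref{point} holds.

(ii) $T$ has an $\omega$-kernel in the mean if both $H(x,y)=K(x,y)$ and $H(x,y)=K(y,x)$ satisfy
\begin{align*}
\int_{r\leq|x-y|\leq2r}|H(x,y)|\,dy&\leq C,\\
\int_{r\leq|x-y|\leq2r}\big(|H(x+h,y)-H(x,y)|+|H(x,y+h)-H(x,y)|\big)\,dy&\leq C\omega\Big(\frac{|h|}r\Big)
\end{align*}
for all $x\in\re$, $r>0$ and $|h|\leq r/2$.

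(iii) $T$ is weakly bounded if there is an $m_0\in\N$ such that $|\la T\varphi,\psi\ra|\leq Cr^n$ whenever $\varphi,\psi\in\cD$ are supported in a common ball of radius $r$ and $|\partial^\alpha\varphi|,|\partial^\alpha\psi|\leq r^{-|\alpha|}$ for $|\alpha|\leq m_0$.

(iv) With $\eta_l=\eta(2^l\cdot)$, we put $\la T1,g\ra=\lim_{l\to-\infty}\la T\eta_l,g\ra$ for $g\in\cD$ with $\int g=0$.
\end{Definition}

Clearly (i) implies (ii). Conditions (i)--(iii) are invariant under transposition and under dilations. The existence of the limit in (iv) under $(D_0)$ is part of Lemma \ref{near}.

\section{Atomic decompositions}

In this section $w\in\cA_p$, $l\in\N_0$ and $k\in\N$. We write $d_l(j)$ for the distance from $j$ to the interval $[l,l+k]$.

\subsection{Atoms with two scales}

\begin{Definition}
A function $a$ is an atom of level $l$ and depth $k$ in $L_p(w)$ if
\begin{align}
\label{smooth}
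\|a\|_{p,w}\leq1,\qquad\|\nabla a\|_{p,w}\leq2^{l+k},
\end{align}
and if for every $\psi\in\cS$
\begin{align}
\label{moment}
\Big|\int\psi(x)a(x)\,dx\Big|\leq2^{-l}\big(\|\psi\|_{p',w'}+\|\nabla\psi\|_{p',w'}\big).
\end{align}
\end{Definition}

\begin{Remark}
These are the smoothness and moment conditions of \cite[Definition 2.1]{Sch13}, both of order one, with two changes. We measure them in integral norms, so that one atom represents a whole level and no support condition is needed. And we allow the gap $k$ between the two scales. As in \cite{Sch13}, the moment condition is void at level $0$.
\end{Remark}

\begin{Lemma}
\label{decay}
Every atom of level $l$ and depth $k$ satisfies $\|D_ja\|_{p,w}\leq C2^{-d_l(j)}$ for $j\in\N_0$.
\end{Lemma}
\begin{proof}
We use Proposition \ref{facts}(i). For $l\leq j\leq l+k$ the bound $\|a\|_{p,w}\leq1$ suffices. For $j>l+k$ the cancellation of $D_j$ meets the smoothness of $a$:
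\begin{align*}
\|D_ja\|_{p,w}\leq C2^{-j}\|\nabla a\|_{p,w}\leq C2^{l+k-j}.
\end{align*}
For $j<l$ the roles are reversed. Taking $\psi=D_jh$ with $h\in\cS$ in \eqref{moment}, we get $|\la D_ja,h\ra|\leq C2^{j-l}\|h\|_{p',w'}$.
\end{proof}

\subsection{Local means}
The frequencies between $l$ and $l+k$ have to be kept together. So we use the quantities
\begin{align*}
\lambda_l(f)=\Big\|\sum_{j=l}^{l+k}D_jf\Big\|_{p,w}+\sum_{j\notin[l,l+k]}2^{-d_l(j)/2}\|D_jf\|_{p,w}.
\end{align*}

\begin{Lemma}
\label{means}
For $1\leq q\leq\infty$ and $f\in\cS$ we have
\begin{align*}
\big\|\{\lambda_l(f)\}_{l\in\N_0}|\ell_q\big\|\leq C\,k^{\max(\frac1p,\frac1q,\frac12)}\,\|f|B^0_{p,q}(w)\|.
\end{align*}
\end{Lemma}
\begin{proof}
Let $x_j=\|D_jf\|_{p,w}$ and $u=\min(p,2)$. We apply Proposition \ref{facts}(ii), followed by Minkowski's inequality if $p\geq2$ and by $\ell_p\hookrightarrow\ell_2$ if $p\leq2$. Together with H\"older's inequality this gives
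\begin{align*}
\Big\|\sum_{j=l}^{l+k}D_jf\Big\|_{p,w}\leq C\Big(\sum_{j=l}^{l+k}x_j^u\Big)^{\frac1u}\leq Ck^{(\frac1u-\frac1q)_+}\Big(\sum_{j=l}^{l+k}x_j^q\Big)^{\frac1q}.
\end{align*}
Each $j$ occurs for at most $k+1$ values of $l$, so the $\ell_q$-norm over $l$ contributes a further factor $(k+1)^{1/q}$. The second part of $\lambda_l(f)$ equals $\sum_{\nu\geq1}2^{-\nu/2}(x_{l-\nu}+x_{l+k+\nu})$, and its $\ell_q$-norm is at most $C\|\{x_j\}|\ell_q\|$.
\end{proof}

\subsection{Sums of atomic operators}

\begin{Definition}
A bounded operator $E$ on $L_p(w)$ is called atomic of level $l$ and depth $k$ if $E$ and $E^t$ map the unit balls of $L_p(w)$ and $L_{p'}(w')$, respectively, to atoms of level $l$ and depth $k$ in these spaces.
\end{Definition}

\begin{Theorem}
\label{atomic}
Let $1\leq q\leq\infty$. For every $l\in\N_0$ let $E_l$ be atomic of level $l$ and depth $k$. Then, for $f,g\in\cS$,
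\begin{align*}
\sum_{l=0}^\infty|\la E_lf,g\ra|\leq C\,k^{1+\gamma(p,q)}\,\|f|B^0_{p,q}(w)\|\cdot\|g|B^0_{p',q'}(w')\|.
\end{align*}
\end{Theorem}
\begin{proof}
Since $D_j=\tilde D_jD_j$, Lemma \ref{decay} for the atoms produced by $E_l$ and by $E_l^t$ yields
\begin{align*}
|\la E_lh,D_jg\ra|&\leq C2^{-d_l(j)}\|h\|_{p,w}\|D_jg\|_{p',w'},\\
|\la E_lD_if,h\ra|&\leq C2^{-d_l(i)}\|D_if\|_{p,w}\|h\|_{p',w'}
\end{align*}
for all $h$ in the respective spaces. The geometric mean of the two estimates gives
\begin{align*}
|\la E_lD_if,D_jg\ra|\leq C2^{-d_l(i)/2}\,2^{-d_l(j)/2}\|D_if\|_{p,w}\|D_jg\|_{p',w'}.
\end{align*}
Now write $f$ as the sum of $\sum_{i=l}^{l+k}D_if$ and the single terms $D_if$, $i\notin[l,l+k]$, and do the same for $g$. For the pair of the two long sums we use $\|E_l\|\leq1$, and for all other pairs the three estimates above. We obtain
\begin{align*}
|\la E_lf,g\ra|\leq C\lambda_l(f)\lambda_l'(g),
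\end{align*}
where $\lambda'_l$ is formed with $p'$ and $w'$. H\"older's inequality in $l$ and two applications of Lemma \ref{means} finish the proof, because
\begin{align*}
\max\Big(\frac1p,\frac1q,\frac12\Big)+\max\Big(\frac1{p'},\frac1{q'},\frac12\Big)=1+\gamma(p,q).
\end{align*}
\end{proof}

\section{Key theorems}

\subsection{Splitting the kernel}
In this and the next subsection $T$ is weakly bounded, and we treat two situations at once.
\begin{itemize}
\item[(P)] $T$ has an $\omega$-kernel, $w\in\cA_p$ is arbitrary, and $N_l=N_l^\infty$.
\item[(M)] $T$ has an $\omega$-kernel in the mean, $w=1$, and $N_l=N_l^1$.
\end{itemize}
Here, for an integral operator $R$ which we identify with its kernel,
\begin{align*}
N_l^\infty(R)&=\sup_{x,y}\,2^{-ln}(1+2^l|x-y|)^{2n+2}|R(x,y)|,\\
N_l^1(R)&=\sup_x\int(1+2^l|x-y|)^{n+1}\big(|R(x,y)|+|R(y,x)|\big)\,dy .
\end{align*}
We have $N_l^1\leq CN_l^\infty$. The maximal theorem in case (P) and Schur's test in case (M) show
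\begin{align}
\label{schur}
\|Rf\|_{p,w}\leq CN_l(R)\|f\|_{p,w}.
\end{align}

For $l\in\Z$ let $U_l$ be the operator with Schwartz kernel $\eta_l(x-y)\cK$, and let $T_l=U_l-U_{l+1}$. The kernel of $T_l$ is the function
\begin{align*}
K_l(x,y)=K(x,y)\zeta_l(x-y),\qquad\zeta_l=\eta_l-\eta_{l+1},
\end{align*}
which is supported in $\{2^{-l-1}\leq|x-y|\leq2^{-l+1}\}$. For $f,g\in\cS$ we have $\la U_lf,g\ra\to\la Tf,g\ra$ as $l\to-\infty$. We put $t_l=T_l1$.

\begin{Lemma}
\label{far}
(i) $N_l(T_l)\leq C$, and $N_l(S_jT_lS_j-T_l)\leq C\omega(2^{l-j})$ for $j\geq l$.

(ii) $|t_l(x)|\leq C$ and $|t_l(x+h)-t_l(x)|\leq C\omega(2^l|h|)$ for all $x,h\in\re$.
\end{Lemma}
\begin{proof}
The bounds for $N_l(T_l)$ and $|t_l|$ follow from the size condition. Let $\tau R=R(\cdot+u,\cdot+v)$ and $\varrho=2^l(|u|+|v|)$. Then $N_l(\tau R)\leq(1+\varrho)^{2n+2}N_l(R)$. We claim that
\begin{align}
\label{shift}
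N_l(\tau K_l-K_l)\leq C(1+\varrho)^{2n+2}\omega(\varrho).
\end{align}
For $\varrho\geq\frac18$ this is the triangle inequality. For $\varrho<\frac18$ we may shift one variable at a time, say $v=0$. Then $\tau K_l-K_l$ equals
\begin{align*}
\big(K(x+u,y)-K(x,y)\big)\zeta_l(x+u-y)+K(x,y)\big(\zeta_l(x+u-y)-\zeta_l(x-y)\big).
\end{align*}
Both terms are supported in $\{2^{-l-2}\leq|x-y|\leq2^{-l+2}\}$, and their $N_l$-norms are at most $C\omega(4\varrho)$ and $C\varrho$. By \eqref{subadd} both are at most $C\omega(\varrho)$. This proves \eqref{shift}.

The kernel of $S_jT_lS_j-T_l$ is $\iint\phi_j(u)\phi_j(v)(\tau K_l-K_l)\,du\,dv$. With $\sigma=2^j(|u|+|v|)\geq\varrho$ we have $\omega(\varrho)\leq(1+\sigma)\omega(2^{l-j})$, so (i) follows from the decay of $\phi$. Part (ii) follows from \eqref{shift} if $2^l|h|\leq1$, and from the boundedness of $t_l$ otherwise.
\end{proof}

\begin{Lemma}
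\label{near}
(i) $U_l1$ is a tempered distribution. For $j\in\{l,l+1\}$ we have $N_l^\infty(S_jU_lS_j)\leq C$ and $(S_jU_lS_j)1=S_j(U_l1)$.

(ii) Assume $(D_0)$. Then $\lim_{l\to-\infty}\la U_l1,g\ra$ exists for all $g\in\cS$ with $\int g=0$ and is continuous in $g$. For $g\in\cD$ it equals $\la T1,g\ra$, and we use this notation for all such $g$.

(iii) If $f,g\in\cS$, then $\la TS_jf,g\ra$, $\la Tf,S_jg\ra$ and $\la TS_jf,S_jg\ra$ tend to $0$ as $j\to-\infty$.
\end{Lemma}
\begin{proof}
Let $B_m$ be the ball with centre $2^{-l}m$, $m\in\Z^n$, and radius $c2^{-l}$, with $c$ large. There is an $m_1\in\N$ such that
\begin{align}
\label{wbp}
|\la\eta_l(x-y)\cK,G\ra|\leq C2^{-ln}\sum_{m\in\Z^n}\max_{|\alpha|\leq m_1}2^{-l|\alpha|}\sup_{B_m\times B_m}|\partial^\alpha G|
\end{align}
for $G\in\cS(\mathbb{R}^{2n})$. Indeed, a partition of unity in $x$ splits $\eta_l(x-y)G$ into pieces supported in $B_m\times B_m$. We expand each piece into a Fourier series on a larger cube and multiply by a cut-off function of product type. The terms are tensor products, to which weak boundedness applies, and the decay of the Fourier coefficients makes the series converge.

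Estimate \eqref{wbp} extends the left-hand side to all smooth $G$ for which the right-hand side is finite. In particular $U_l1\in\cS'$. Taking $G=\phi_j(x-\cdot)\otimes\phi_j(y-\cdot)$, we bound the kernel of $S_jU_lS_j$ by
\begin{align*}
C2^{ln}\sum_m(1+|2^lx-m|)^{-3n-3}(1+|2^ly-m|)^{-3n-3}\leq C2^{ln}(1+2^l|x-y|)^{-2n-2}.
\end{align*}
The same majorant allows integration in $y$ under the pairing. This proves (i).

If $\int g=0$, then Lemma \ref{far}(ii) and \eqref{subadd} give
\begin{align*}
|\la t_l,g\ra|\leq\int|t_l(x)-t_l(0)|\,|g(x)|\,dx\leq C\omega(2^l)\int(1+|x|)|g(x)|\,dx,
\end{align*}
which is summable over $l<0$. For $g\in\cD$ and $l\to-\infty$,
\begin{align*}
\la U_l1,g\ra-\la T\eta_l,g\ra=\iint K(x,y)g(x)\big(\eta_l(x-y)-\eta_l(y)\big)\,dy\,dx=O(2^l),
\end{align*}
since the bracket is $O(2^l)$ and vanishes unless $|x-y|\sim2^{-l}$. This proves (ii).

For (iii) let $u,v$ vary in a bounded subset of $\cS$, and let $u_j=2^{jn}u(2^j\cdot)$, $v_i=2^{in}v(2^i\cdot)$ with $j\leq i$. We write $T=U_i+\sum_{l<i}T_l$. By \eqref{wbp} and Lemma \ref{far}, each of $\la U_iu_j,v_i\ra$ and $\la T_lu_j,v_i\ra$ is $O(2^{jn})$. On the support of $K_l$ one of $|x|,|y|$ is at least $2^{-l-2}$. For $l<j$ this improves the bound to $O(2^{jn}2^{l-j})$. Hence
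\begin{align*}
|\la Tu_j,v_i\ra|\leq C(1+i-j)2^{jn},
\end{align*}
and likewise for $T^t$. For $j\leq0$ the functions $S_jf$ and $S_jg$ have the form $u_j$. So (iii) follows with $i=0$ and $i=j$.
\end{proof}

\subsection{Decomposition into atomic operators}
For $V=U_l$ or $V=T_l$ we define
\begin{align*}
\Psi_j(V)=S_jVS_j-S_{j-1}VS_{j-1}-P_j[V1]-P_j[V^t1]^t .
\end{align*}
This expression is linear in $V$, and $\Psi_j(V)^t=\Psi_j(V^t)$. The next lemma is the central step.

\begin{Lemma}
\label{block}
There is a constant $C$ such that for all $l\in\N_0$ and $k\in\N$ the operators
\begin{align*}
\frac1C\,\Psi_{l+1}(U_l)\qquad\text{and}\qquad\frac{1}{C\omega(2^{-k})}\sum_{j=l+k+1}^{l+2k}\Psi_j(T_l)
\end{align*}
are atomic of level $l$, with depth $1$ and $2k$, respectively.
\end{Lemma}
\begin{proof}
Let $(V,j_0,j_1,\varepsilon)$ be $(U_l,l,l+1,1)$ in the first case and $(T_l,l+k,l+2k,\omega(2^{-k}))$ in the second. All sums below run over $j_0<j\leq j_1$. By telescoping,
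\begin{align*}
E:=\sum_j\Psi_j(V)=R-\sum_jP_j[V1]-\sum_jP_j[V^t1]^t,\qquad R=S_{j_1}VS_{j_1}-S_{j_0}VS_{j_0}.
\end{align*}
Lemmas \ref{far}(i) and \ref{near}(i) show that
\begin{align}
\label{R}
N_l(R)\leq C\varepsilon,\qquad R1=\sum_j\Delta_j(V1).
\end{align}
We prove three estimates, for $f\in L_p(w)$ and $\psi\in\cS$:
\begin{align}
\label{three}
\begin{split}
\|Ef\|_{p,w}&\leq C\varepsilon\|f\|_{p,w},\qquad\|\nabla Ef\|_{p,w}\leq C\varepsilon2^{j_1}\|f\|_{p,w},\\
\|E\psi\|_{p,w}&\leq C\varepsilon2^{-l}\|\nabla\psi\|_{p,w}.
\end{split}
\end{align}
By symmetry they hold for $E^t$ in $L_{p'}(w')$ as well. The first two give \eqref{smooth}. The third one, for $E^t$ and for $E$, gives \eqref{moment} for $Ef$ and for $E^tf$, respectively.

\emph{Size.} The operator $R$ is covered by \eqref{schur}. If $V=U_l$, the second sum has the single term $f\mapsto R1\cdot S_{l-2}f$, and $R1$ is bounded. If $V=T_l$, then $\Delta_jt_l=\Delta_jb$ for all $j>j_0$, where $b=t_l-S_{j_0-1}t_l$. By Lemma \ref{far}(ii) and \eqref{subadd} we have $\|b\|_\infty\leq C\omega(2^{-k})$. So Proposition \ref{facts}(iii) bounds the norm of $\sum_jP_j[t_l]$ by $C\varepsilon$. The same argument for $V^t$ in $L_{p'}(w')$ handles the last sum.

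\emph{Smoothness.} The spectrum of $Ef$ lies in $\{|\xi|\leq2^{j_1+2}\}$. Thus $Ef=S_{j_1+2}Ef$, and Proposition \ref{facts}(i) applies.

\emph{Cancellation.} Let $\psi_0=S_{l-3}\psi$. The size estimate and Proposition \ref{facts}(i) give
\begin{align*}
\|E(\psi-\psi_0)\|_{p,w}\leq C\varepsilon2^{-l}\|\nabla\psi\|_{p,w}.
\end{align*}
The spectrum of $\psi_0$ lies in $\{|\xi|\leq2^{l-2}\}$. For $j>l$ it follows that $S_{j-3}\psi_0=\psi_0$. It also follows that $P_j[V^t1]^t\psi_0=S_{j-3}(\Delta_j(V^t1)\cdot\psi_0)=0$, because the product has its spectrum in $\{|\xi|\geq3\cdot2^{j-3}\}$. By \eqref{R} we are left with a commutator,
\begin{align*}
E\psi_0(x)=R\psi_0(x)-R1(x)\psi_0(x)=\int R(x,y)\big(\psi_0(y)-\psi_0(x)\big)\,dy .
\end{align*}
From $\nabla\psi_0=\phi_{l-3}*\nabla\psi$ we get $|\nabla\psi_0(z)|\leq C(1+2^l|x-z|)^nM(\nabla\psi)(x)$ for all $x$ and $z$. The mean value theorem now yields
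\begin{align*}
|E\psi_0|\leq C2^{-l}N_l^1(R)\,M(\nabla\psi),
\end{align*}
and \eqref{three} is proved.
\end{proof}

\begin{Proposition}
\label{core}
Let $1\leq q\leq\infty$ and assume $(D_\gamma)$ with $\gamma=\gamma(p,q)$. Then for all $f,g\in\cS$ with compact spectrum
\begin{align*}
\Big|\sum_{j=1}^\infty\la\Psi_j(U_0)f,g\ra\Big|\leq C\,\|f|B^0_{p,q}(w)\|\cdot\|g|B^0_{p',q'}(w')\|.
\end{align*}
\end{Proposition}
\begin{proof}
For large $j$, depending only on $f$ and $g$, we have $\la\Psi_j(V)f,g\ra=0$ for every $V$. So all sums in this proof are finite after pairing with $f$ and $g$. We insert $U_0=U_{j-1}+\sum_{l=0}^{j-2}T_l$ and sort the terms by the size of $j-l$:
\begin{align*}
\sum_{j=1}^\infty\Psi_j(U_0)=\sum_{l=0}^\infty\Psi_{l+1}(U_l)+\sum_{k=1,2,4,\ldots}\ \sum_{l=0}^\infty\ \sum_{j=l+k+1}^{l+2k}\Psi_j(T_l).
\end{align*}
By Lemma \ref{block} and Theorem \ref{atomic} the assertion holds with the constant
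\begin{align*}
C\Big(1+\sum_{k=1,2,4,\ldots}k^{1+\gamma}\omega(2^{-k})\Big),
\end{align*}
which is finite by \eqref{condense}.
\end{proof}

\begin{Remark}
The smoothness of $K$ was used once for each block of $k$ consecutive values of $j$. Estimating these $k$ terms separately would cost another factor $k$.
\end{Remark}

\subsection{Boundedness}
We say that $T$ is admissible for $A^0_{p,q}$ if it is weakly bounded and one of the following holds.
\begin{itemize}
\item $A=B$, $1\leq q\leq\infty$, $T$ has an $\omega$-kernel in the mean, and $(D_\gamma)$ holds with $\gamma=\gamma(p,q)$.
\item $A=F$, $1<q<\infty$, $T$ has an $\omega$-kernel, and $(D_\gamma)$ holds with $\gamma=\gamma(q,q)=|\frac1q-\frac12|$.
\end{itemize}
We begin with local operators. For them $T=U_0$, and $T1$ means $U_01$.

\begin{Theorem}
\label{local}
Let $T$ be admissible for $A^0_{p,q}$ and let $K(x,y)=0$ for $|x-y|\geq1$. Assume that $T1$ and $T^t1$ are bounded functions with modulus of continuity $C\omega$. Then $T$ is bounded on $A^0_{p,q}$.
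\end{Theorem}
\begin{proof}
Let us first be in situation (P) or (M), with $(D_{\gamma(p,q)})$. For $f,g\in\cS$ with compact spectrum we may use
\begin{align*}
T=\sum_{j\geq1}\Psi_j(U_0)+S_0U_0S_0+\sum_{j\geq1}P_j[T1]+\sum_{j\geq1}P_j[T^t1]^t .
\end{align*}
The first sum is covered by Proposition \ref{core}. The remaining terms lack cancellation, but \eqref{moment} requires none at level $0$. The operators $S_0U_0S_0$ and $P_1[T1]$ are multiples of atomic operators of level $0$ and depth $1$. The first two steps in the proof of Lemma \ref{block}, with $b=T1-S_{k-1}T1$, show that $\sum_{k<j\leq2k}P_j[T1]$ is $C\omega(2^{-k})$ times an atomic operator of level $0$ and depth $2k$. We apply Theorem \ref{atomic} and sum over $k=1,2,4,\ldots$. The terms with $T^t1$ are symmetric. By density in $\cS$ and Remark \ref{dual}, $T$ is bounded on $B^0_{p,q}(w)$.

Situation (M) is the case $A=B$. For $A=F$ we use situation (P) with $q$ in place of $p$. It gives
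\begin{align*}
\Big\|\Big(\sum_j|D_jTf|^q\Big)^{\frac1q}\Big\|_{q,w}\leq C\Big\|\Big(\sum_j|D_jf|^q\Big)^{\frac1q}\Big\|_{q,w}\quad\text{for all }w\in\cA_q,
\end{align*}
and Proposition \ref{facts}(iv) concludes the proof.
\end{proof}

\begin{Remark}
The assumption on $T1$ and $T^t1$ is an approximate moment condition. If $a\in\cD$ has mean zero and is supported in a ball of radius $r$, then the means of $Ta$ and $T^ta$ need not vanish, but they are $O(\omega(r)\|a\|_1)$. The case $K=0$ is that of pointwise multipliers.
\end{Remark}

\begin{Theorem}
\label{global}
Let $T$ be admissible for $A^0_{p,q}$. Then $T-\Pi_{T1}-\Pi_{T^t1}^t$ is bounded on $\dot A^0_{p,q}$. In particular, $T$ is bounded on $\dot A^0_{p,q}$ if $T1=T^t1=0$.
\end{Theorem}
\begin{proof}
Again let us first be in situation (P) or (M), with $(D_{\gamma(p,q)})$. Fix $f,g\in\cZ$. We apply Proposition \ref{core} to the operator with Schwartz kernel $2^{mn}\cK(2^mx,2^my)$, the functions $f(2^m\cdot)$, $g(2^m\cdot)$ and the weight $w(2^m\cdot)$. The constants do not depend on $m\in\N$. For large $m$ the dilated functions have their spectra in $\{|\xi|\geq2\}$, so their inhomogeneous and homogeneous norms coincide. Scaling back we obtain
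\begin{align*}
\Big|\sum_{j>-m}\la\Psi_j(U_{-m})f,g\ra\Big|\leq C\,\|f|\dot B^0_{p,q}(w)\|\cdot\|g|\dot B^0_{p',q'}(w')\|.
\end{align*}
For large $m$ the sum on the left equals
\begin{align*}
\la U_{-m}f,g\ra-\la\Pi_{U_{-m}1}f,g\ra-\la f,\Pi_{U^t_{-m}1}g\ra .
\end{align*}
By \eqref{parapair} and Lemma \ref{near}(ii) this tends to $\la(T-\Pi_{T1}-\Pi^t_{T^t1})f,g\ra$. So the operator is bounded on $\dot B^0_{p,q}(w)$ by Remark \ref{dual}. The $F$-case follows by extrapolation as before.
\end{proof}

We arrive at the main result.

\begin{Theorem}
\label{T1}
Let $\omega$ satisfy the Dini condition $(D_0)$ and let $T$ have an $\omega$-kernel, or only an $\omega$-kernel in the mean. Then $T$ extends to a bounded operator on $L_2(\re)$ if and only if $T$ is weakly bounded and $T1,T^t1\in BMO$. In this case $T$ is bounded on $L_p(\re)$ for $1<p<\infty$.
\end{Theorem}
\begin{proof}
Under $(D_0)$ the kernel and its transpose satisfy H\"ormander's condition. So the necessity and the passage from $L_2$ to $L_p$ are classical, see \cite{Duo01,Ste93}.

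For the sufficiency we note that $\gamma(2,2)=0$ and $\|f|\dot B^0_{2,2}\|\sim\|f\|_2$. Theorem \ref{global} and Proposition \ref{facts}(iii) give
\begin{align*}
|\la Tf,g\ra|\leq C\|f\|_2\|g\|_2\quad\text{for }f,g\in\cZ .
\end{align*}
If $f,g\in\cS$ have compact spectrum, we apply this to $f-S_jf$ and $g-S_jg$ and let $j\to-\infty$, using Lemma \ref{near}(iii). Such functions are dense in $\cS$, so the estimate holds for all $f,g\in\cS$.
\end{proof}

\subsection{Sharpness}
Let $Q_l=S_{2l-2}$. Its symbol equals $1$ for $|\xi|\leq4^l/4$ and vanishes for $|\xi|\geq4^l/2$. We regard functions of one variable as functions of $x_1$ on $\re$.

\begin{Lemma}
\label{model}
Let $L\geq1$. For $l\in\N_0$ let $u_l,v_l$ be trigonometric polynomials which are bounded by $1$ and whose frequencies lie in $4^l\Z\setminus\{0\}$ and have modulus at most $4^lL$. Put
\begin{align*}
Vf=\sum_{l=0}^\infty u_l\,Q_l(v_lf).
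\end{align*}
Then the following holds with constants depending only on $n$ and $\eta$. The operator $V$ is weakly bounded, and its kernel satisfies \eqref{point} with the modulus $\min(1,Lt)$. For $f\in\cS$ and $1\leq r\leq\infty$,
\begin{align*}
\|Vf\|_r+\|V^tf\|_r\leq C\|\nabla f\|_r,\qquad\int Vf=\int V^tf=0 .
\end{align*}
\end{Lemma}
\begin{proof}
Since $Q_lv_l=0$, we have
\begin{align*}
Q_l(v_lf)(x)=\int\phi_{2l-2}(x-y)v_l(y)\big(f(y)-f(x)\big)\,dy .
\end{align*}
Thus $\|Q_l(v_lf)\|_r\leq C4^{-l}\|\nabla f\|_r$, which can be summed. From $Q_lu_l=0$ we get $\int Vf=0$. The transpose has the same form as $V$.

We also have $\|Q_l(v_lf)\|_\infty\leq C4^{ln}\|f\|_1$. For a bump function $\varphi$ of radius $\rho$ as in the definition of weak boundedness this gives
\begin{align*}
\|V\varphi\|_\infty\leq C\sum_l\min\big(4^{ln}\rho^n,\,4^{-l}\rho^{-1}\big)\leq C .
\end{align*}
Finally, the kernel $\sum_lu_l(x)\phi_{2l-2}(x-y)v_l(y)$ is bounded by $C|x-y|^{-n}$. By Bernstein's inequality its gradient is bounded by $CL|x-y|^{-n-1}$.
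\end{proof}

\begin{Remark}
\label{sums}
By the uniformity of these estimates, any series $T=\sum_kc_kV_k$ of such operators with $\sum|c_k|<\infty$ maps $\cS$ continuously to $L_1\cap L_2$ and is weakly bounded. It satisfies $T1=T^t1=0$, because $T^tg$ and $Tg$ are integrable with mean zero. If $L_k$ is the parameter of $V_k$, its kernel has the modulus $\sum_k|c_k|\min(1,L_kt)$.
\end{Remark}

We shall use the Riesz products
\begin{align*}
\rho_k(t)=\frac13\Big(\prod_{m=1}^k\Big(1+\frac{\ii}{\sqrt k}\cos4^mt\Big)-1\Big).
\end{align*}
They satisfy $|\rho_k|\leq(\sqrt e+1)/3\leq1$ and have degree at most $4^{k+1}$. An integer has at most one representation $\sum\epsilon_m4^m$ with $\epsilon_m\in\{0,\pm1\}$. Hence $\rho_k$ has mean zero, and for $m\in\N_0$ its Fourier coefficient at $4^m$ is $\ii/(6\sqrt k)$ if $1\leq m\leq k$ and zero otherwise.

\begin{Theorem}
\label{sharp}
Let $\omega$ be a modulus of continuity.

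(i) If $(D_0)$ fails, there is a weakly bounded operator $T$ with an $\omega$-kernel and $T1=T^t1=0$ which is unbounded on $L_p(\re)$ for every $1<p<\infty$.

(ii) Let $\gamma=\gamma(p,q)$ if $A=B$, $1\leq q\leq\infty$, and $\gamma=|\frac1q-\frac12|$ if $A=F$, $1<q<\infty$. If
\begin{align}
\label{toobig}
\sup_{k\in\N}\,k^{1+\gamma}\omega(2^{-k})=\infty,
\end{align}
then there is a weakly bounded operator $T$ with an $\omega$-kernel and $T1=T^t1=0$ which is unbounded on $\dot A^0_{p,q}$.
\end{Theorem}
\begin{proof}
Fix a real $h\in\cS$ with $\|h\|_2=1$ and spectrum in $\{|\xi|\leq\frac14\}$.

\emph{Proof of (i).} Let $V_k$ be the operator of Lemma \ref{model} with $u_l=\rho_k(4^l\cdot)$, $v_l=\overline{u_l}$ and $L=4^{k+1}$. We put
\begin{align*}
T=\sum_{k=1}^\infty c_kV_k,\qquad c_k=\omega(8^{-k})-\omega(8^{-k-1})\geq0 .
\end{align*}
Let $8^{-k_0}\leq t<8^{1-k_0}$ with $k_0\in\N$. Then $\sum_{k\geq k_0}c_k\leq\omega(t)$. For $k<k_0$, \eqref{subadd} gives $c_k\leq2\cdot8^{-k}\omega(t)/t$. Therefore
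\begin{align*}
\sum_kc_k\min(1,4^{k+1}t)\leq\omega(t)+8\sum_k2^{-k}\omega(t)\leq9\,\omega(t).
\end{align*}
By Remark \ref{sums}, $T$ satisfies the hypotheses.

Now let $f=h\sum_{m=1}^Ne^{\ii4^mx_1}$, so that $\|f\|_2^2=N$. Since $0\leq\eta\leq1$,
\begin{align*}
\la V_kf,\bar f\ra=\sum_l\la Q_l(v_lf),\overline{v_lf}\ra\geq\sum_l\|Q_l(v_lf)\|_2^2 .
\end{align*}
The function $v_lf$ is $h$ times a trigonometric polynomial with frequencies $4^m-4^l\nu$, $\nu\in\Z\setminus\{0\}$. Each of them is zero or has modulus at least $\frac34\cdot4^l$, so $Q_l$ keeps exactly the constant term. For $0\leq l\leq N-k$ this gives $Q_l(v_lf)=-\ii\sqrt k\,h/6$. Consequently
\begin{align*}
\frac{\la Tf,\bar f\ra}{\|f\|_2^2}\geq\frac1{72}\sum_{k\leq N/2}kc_k .
\end{align*}
As $\sum_kkc_k=\sum_k\omega(8^{-k})=\infty$, the operator $T$ is unbounded on $L_2$. It is Hermitian, so by duality and interpolation it cannot be bounded on any $L_p$.

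\emph{Proof of (ii).} Fix $k\in\N$. Let $[\,\cdot\,]$ denote the mean of a $2\pi$-periodic function, and write $G^*(x)=G(4^kx_1)$. Let $G,H,u,v$ be trigonometric polynomials with mean zero and degree at most $4^{2k+1}$, where $|u|,|v|\leq1$. The operator
\begin{align*}
W_kf=\sum_{l=1}^ku^*Q_l(v^*f)
\end{align*}
is covered by Lemma \ref{model} with $L=4^{3k+1}$. The functions $f=hG^*$ and $g=hH^*$ belong to $\cZ$. For $1\leq l\leq k$ we have $Q_l(v^*f)=[vG]h$, and so
\begin{align}
\label{pairing}
\la W_kf,g\ra=k\,[vG]\,[uH].
\end{align}
We consider three choices of the pair $(G,v)$.
\begin{itemize}
\item[(a)] $G=e^{\ii t}$ and $v=\overline G$. Then $[vG]=1$ and $\|f|\dot A^0_{p,q}\|\leq C$.
\item[(b)] $G=\sum_{m=1}^ke^{\ii4^mt}$ and $v=\overline{\rho_k}$. Then $|[vG]|=\sqrt k/6$ and $\|f|\dot A^0_{p,q}\|\leq Ck^{1/q}$.
\item[(c)] $G=\sum_{m=1}^k\sigma(t-2\pi m/k)e^{\ii4^{k+m}t}$ and $v=\overline G$, where
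\begin{align*}
\sigma(t)=\frac1k\sum_{|\nu|<k}\Big(1-\frac{|\nu|}k\Big)e^{\ii\nu t}
\end{align*}
is a multiple of the Fej\'er kernel. We have $0\leq\sigma\leq1$, $[\sigma]=1/k$ and $\sum_m\sigma(t-2\pi m/k)=1$. Hence $|v|\leq1$ and $[vG]=k[\sigma^2]\geq\frac23$. Moreover $\|f|\dot B^0_{p,q}\|\leq Ck^{1/q-1/p}$.
\end{itemize}
To check the norm estimates, note that in each case the summands $f_m$ of $f$ have their spectra in annuli $\{r_m/2\leq|\xi|\leq2r_m\}$, where the $r_m$ are distinct powers of $4$. So each $\Delta_j$ meets a bounded number of summands, and conversely. In (a) and (b) we have $|\Delta_jf_m|\leq CMh$. In (c) we have $\|f_m\|_p^p\leq C[\sigma^p]\leq C/k$.

Taking the best of the three choices, we get
\begin{align*}
|[vG]|\geq c\,k^{\max(\frac1p,\frac1q,\frac12)-\frac1q}\,\|f|\dot B^0_{p,q}\|.
\end{align*}
For $A=F$, the choices (a) and (b) give the same with $\frac1p$ omitted. We select $(H,u)$ in the same way for $p',q'$. Then \eqref{pairing} becomes
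\begin{align*}
|\la W_kf,g\ra|\geq c\,k^{1+\gamma}\,\|f|\dot A^0_{p,q}\|\cdot\|g|\dot A^0_{p',q'}\|.
\end{align*}

By \eqref{subadd} we have $\omega(1/L)\min(1,Lt)\leq2\omega(t)$. So for every $\epsilon\in\ell_1$ the operator
\begin{align*}
T_\epsilon=\sum_k\epsilon_k\,\omega(4^{-3k-1})\,W_k
\end{align*}
satisfies the hypotheses, by Remark \ref{sums}. Consider the continuous functionals $\epsilon\mapsto\la T_\epsilon f,g\ra$ on $\ell_1$, where $f,g\in\cZ$ have norm one in $\dot A^0_{p,q}$ and $\dot A^0_{p',q'}$, respectively. By \eqref{toobig} and the monotonicity of $\omega$, their norms are unbounded. The Banach-Steinhaus theorem provides an $\epsilon$ for which $T_\epsilon$ violates \eqref{bilinear}.
\end{proof}

\begin{Remark}
Theorems \ref{T1} and \ref{sharp}(i) characterize the admissible moduli for $L_p(\re)$ completely. For the other spaces let $\omega(t)\sim(1+\log\frac1t)^{-\beta}$ near $0$. Then the last assertion of Theorem \ref{global} holds if $\beta>1+\gamma$ and fails if $\beta<1+\gamma$. So $(D_\gamma)$ cannot be replaced by $(D_{\gamma'})$ with any $\gamma'<\gamma$. For $\gamma>0$ we have not decided the case of moduli which satisfy neither $(D_\gamma)$ nor \eqref{toobig}.
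\end{Remark}

\begin{thebibliography}{99}

\bibitem{AMV22} E.~Airta, H.~Martikainen and E.~Vuorinen. Product space singular integrals with mild kernel regularity. \emph{J. Geom. Anal.} 32 (2022).

\bibitem{BCR91} G.~Beylkin, R.~Coifman and V.~Rokhlin. Fast wavelet transforms and numerical algorithms I. \emph{Comm. Pure Appl. Math.} 44 (1991), 141--183.

\bibitem{CMP11} D.~Cruz-Uribe, J.~M. Martell and C.~P\'erez. \emph{Weights, Extrapolation and the Theory of Rubio de Francia}. Birkh\"auser, 2011.

\bibitem{DJ84} G.~David and J.-L. Journ\'e. A boundedness criterion for generalized Calder\'on-Zygmund operators. \emph{Ann. of Math.} 120 (1984), 371--397.

\bibitem{DYY98} D.~Deng, L.~Yan and Q.~Yang. Blocking analysis and $T(1)$ theorem. \emph{Sci. China Ser. A} 41 (1998), 801--808.

\bibitem{Duo01} J.~Duoandikoetxea. \emph{Fourier Analysis}. Amer. Math. Soc., 2001.

\bibitem{Fig90} T.~Figiel. Singular integral operators: a martingale approach. In \emph{Geometry of Banach Spaces (Strobl, 1989)}, Cambridge Univ. Press, 1990, 95--110.

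\bibitem{GH18} A.~Grau de la Herr\'an and T.~Hyt\"onen. Dyadic representation and boundedness of nonhomogeneous Calder\'on-Zygmund operators with mild kernel regularity. \emph{Michigan Math. J.} 67 (2018), 757--786.

\bibitem{HH93} Y.-S. Han and S.~Hofmann. $T1$ theorems for Besov and Triebel-Lizorkin spaces. \emph{Trans. Amer. Math. Soc.} 337 (1993), 839--853.

\bibitem{HRT17} T.~Hyt\"onen, L.~Roncal and O.~Tapiola. Quantitative weighted estimates for rough homogeneous singular integrals. \emph{Israel J. Math.} 218 (2017), 133--164.

\bibitem{Kur80} D.~S. Kurtz. Littlewood-Paley and multiplier theorems on weighted $L^p$ spaces. \emph{Trans. Amer. Math. Soc.} 259 (1980), 235--254.

\bibitem{Lac17} M.~T. Lacey. An elementary proof of the $A_2$ bound. \emph{Israel J. Math.} 217 (2017), 181--195.

\bibitem{Mey85} Y.~Meyer. \emph{La minimalit\'e de l'espace de Besov $\dot B^{0,1}_1$ et la continuit\'e des op\'erateurs d\'efinis par des int\'egrales singuli\`eres}. Monograf\'ias de Matem\'aticas 4, Univ. Aut\'onoma de Madrid, 1985.

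\bibitem{Sch13} B.~Scharf. Atomic representations in function spaces and applications to pointwise multipliers and diffeomorphisms, a new approach. \emph{Math. Nachr.} 286 (2013), 283--305.

\bibitem{Skr98} L.~Skrzypczak. Atomic decompositions on manifolds with bounded geometry. \emph{Forum Math.} 10 (1998), 19--38.

\bibitem{Ste93} E.~M. Stein. \emph{Harmonic Analysis}. Princeton Univ. Press, 1993.

\bibitem{Tri83} H.~Triebel. \emph{Theory of Function Spaces}. Birkh\"auser, 1983.

\bibitem{TrW96} H.~Triebel and H.~Winkelvoss. Intrinsic atomic characterizations of function spaces on domains. \emph{Math. Z.} 221 (1996), 647--673.

\bibitem{Zyg59} A.~Zygmund. \emph{Trigonometric Series}. Cambridge Univ. Press, 1959.

\end{thebibliography}

\end{document}
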